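\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cur}{{\mathcal C}}
\newcommand{\into}{\hookrightarrow}
\newcommand{\per}{\operatorname{per}}
\newcommand{\ind}{\operatorname{ind}}
\renewcommand{\epsilon}{\varepsilon}

\title{Beyond the Hutchings criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hutchings criterion obstructs symplectic embeddings between four-dimensional convex toric domains by requiring that, for each lattice polygon, a certain combinatorial problem has a solution. This paper shows that the solutions for different polygons must also be connected to one another through polygons of controlled action. We deduce that for every integer $k\ge2$ and real $b\ge k$, the polydisk $P(a,1)$ embeds into $P(b,k)$, up to an arbitrarily small enlargement, if and only if $a\le k(b-1)$. We also show that no polydisk fills the ball, and we determine the smallest ball into which $P(a,1)$ embeds with an error less than one for all $a$. Symplectic folding into the ball is optimal for $2\le a\le3$, and is never optimal for $a>4$.
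\end{abstract}

\section{Introduction}

\subsection{Some earlier results}

Let $\Omega\subset\R^2_{\ge0}$ be a compact convex set with nonempty interior, which contains the rectangle $[0,\mu_1]\times[0,\mu_2]$ whenever it contains $(\mu_1,\mu_2)$. The associated {\em convex toric domain\/} is
\[
X_\Omega=\{z\in\C^2\mid(\pi|z_1|^2,\pi|z_2|^2)\in\Omega\}.
\]
The rectangle $[0,a]\times[0,b]$ gives the polydisk $P(a,b)$. The triangle with vertices $(0,0)$, $(a,0)$, $(0,b)$ gives the ellipsoid $E(a,b)$, and $B(c)=E(c,c)$ is the ball. We write $X_\Omega\into X_{\Omega'}$ if $X_\Omega$ symplectically embeds into $X_{t\Omega'}$ for all $t>1$, and we set
\[
c_B(a)=\inf\{c\mid P(a,1)\into B(c)\}.
\]

Volume gives $c_B(a)\ge\sqrt{2a}$. For $a\ge2$, Schlenk's multiple folding \cite{schlenk} gives
\begin{equation}
\label{eqn:folding}
c_B(a)\le\min_{j\ge1}\left(\frac{a-2}{2j}+j+2\right),
\end{equation}
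where the first term is $2+a/2$. Hind and Lisi \cite{hl} proved that $c_B(2)=3$. Hutchings \cite[Thm.\ 1.19]{beyond} then used embedded contact homology (ECH) to find a general obstruction to embeddings between convex toric domains, which we recall in \S\ref{sec:statement}. He deduced that $c_B(a)=a+1$ for $1\le a\le2$, and that $c_B(a)=2+a/2$ for $2\le a\le12/5$. Christianson and Nelson \cite{cn} extended the latter range to $a\le(5+\sqrt7)/3\approx2.549$.

A minimality hypothesis in the Hutchings criterion was removed by work of Choi \cite{choi}. Miranda, Salom\~ao and Trejos \cite{mst} have versions of the criterion for other toric domains. Coyne \cite{coyne} has a version for disconnected domains, along with further restrictions from intersection positivity. More sharp obstructions to embedding $P(a,1)$ into polydisks and ellipsoids appear in \cite{beyond,dnnwy}, and, using Lagrangian tori, in \cite{ho,hk,hz}. In particular, inclusion is optimal for the target $P(b,c)$ when $c<2$. The sharp results in these papers concern narrow targets, for which the best embedding is the inclusion or a single fold.

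\subsection{Some new results}

Our main result, Theorem~\ref{thm:main}, adds a connectivity condition to the Hutchings criterion. This condition remains effective for arbitrarily wide targets. We begin with its applications.

\begin{theorem}
\label{thm:polydisk}
Let $a\ge1$ and $b\ge c\ge1$ be real numbers, and let $k=\lfloor c\rfloor$.
\begin{description}
\item{(a)} If $P(a,1)\into P(b,c)$, then $a\le\max\{b,\;k(b+c-k-1)\}$.
\item{(b)} If $a\le k(b-2)+c$, then $P(a,1)\into P(b,c)$.
\end{description}
In particular, if $k\ge2$ is an integer and $b\ge k$, then
\[
P(a,1)\into P(b,k)\quad\Longleftrightarrow\quad a\le k(b-1).
\]
\end{theorem}

For example, $P(a,1)\into P(k,k)$ if and only if $a\le k^2-k$. For real $c\ge2$ the two bounds differ by $(k-1)(c-k)$, independently of $b$. Thus as $b\to\infty$, the fraction of the volume of $P(b,c)$ that a polydisk $P(a,1)$ can occupy tends to $\lfloor c\rfloor/c$.

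\begin{theorem}
\label{thm:ball}
For every $a\ge2$, with $k$ ranging over integers,
\[
\min_{k\ge2,\;k\ne3}\left(\frac{a+1}{k}+\frac{k+1}{2}\right)\;\le\;c_B(a)\;\le\;\min_{k\ge1}\left(\frac{a-1}{k}+\frac{k+3}{2}\right).
\]
\end{theorem}

\begin{corollary}
\label{cor:ball}
Let $a\ge2$.
\begin{itemize}
\item If $a\le3$, then $c_B(a)=2+a/2$.
\item If $a>4$, then the inequality \eqref{eqn:folding} is strict.
\item The two bounds in Theorem~\ref{thm:ball} differ by less than $1$.
\item $c_B(a)\ge\sqrt{2a+2}+1/2$.
\end{itemize}
\end{corollary}

By the last bullet and the known values for $a\le2$, no four-dimensional polydisk fills the ball. In contrast, every sufficiently long ellipsoid does \cite{ms}.

\begin{theorem}
\label{thm:ellipsoid}
Let $p,q\ge2$ be coprime integers, and let $g=(p-1)(q-1)/2$. Then $P(g,1)\into E(p,q)$, and $P(a,1)\into E(p,q)$ implies $a\le g+1$.
\end{theorem}

\begin{remark}
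We do not determine $c_B(a)$ exactly for $a>3$, and we do not close the gap in Theorem~\ref{thm:polydisk} for nonintegral $c>2$. In particular, it remains open whether folding into the ball is optimal for $3<a\le4$.
\end{remark}

\subsection{Connected systems of solutions}
\label{sec:statement}

We first recall some combinatorics from \cite{beyond}. A {\em generator\/} is a commutative monomial $\Lambda$ in symbols $e_{p,q}$, with $p,q\ge0$ coprime, and $h_{p,q}$, with $p,q>0$ coprime. (These are the ``extended convex generators'' of \cite[\S5.1]{beyond}.) Each symbol stands for an edge vector $(p,-q)$. Listed by decreasing slope, these vectors form a path from $(0,y(\Lambda))$ to $(x(\Lambda),0)$. Let $|\Lambda|$ be the closed region between this path and the axes, which may be a segment or a point. We write $\Lambda\subset\Theta$ for $|\Lambda|\subset|\Theta|$.

Let $L(\Lambda)$ be the number of lattice points in $|\Lambda|$. Let $m(\Lambda)$ be the degree of the monomial, and $h(\Lambda)$ its degree in the symbols $h_{p,q}$. We call $\Lambda$ {\em elliptic\/} if $h(\Lambda)=0$. Set
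\[
I(\Lambda)=2(L(\Lambda)-1)-h(\Lambda),\qquad\per(\Lambda)=x(\Lambda)+y(\Lambda)+m(\Lambda).
\]
The {\em action\/} $A_\Omega(\Lambda)$ is the sum, over the symbols of $\Lambda$, of $\max_{\mu\in\Omega}(q\mu_1+p\mu_2)$. For $P(a,b)$ it equals $bx(\Lambda)+ay(\Lambda)$, and for $E(a,b)$ it equals $\max_{\mu\in|\Lambda|}(b\mu_1+a\mu_2)$.

The same formula with $|\Theta|$ in place of $\Omega$ defines the mixed area $Q(\Lambda,\Theta)\ge0$. This is symmetric and additive in each variable, and $Q(\Lambda,\Lambda)$ is twice the area of $|\Lambda|$. By Pick's formula,
\begin{equation}
\label{eqn:pick}
\begin{split}
I(\Lambda)&=Q(\Lambda,\Lambda)+\per(\Lambda)-h(\Lambda)\ge0,\\
I(\Lambda\Theta)&=I(\Lambda)+I(\Theta)+2Q(\Lambda,\Theta).
\end{split}
\end{equation}

Now fix convex toric domains $X_\Omega$ and $X_{\Omega'}$.

\begin{definition}
A generator $\Lambda$ is a {\em solution\/} for an elliptic generator $\Pi$ if there are factorizations $\Lambda=\Lambda^{(1)}\cdots\Lambda^{(n)}$ and $\Pi=\Pi^{(1)}\cdots\Pi^{(n)}$, with $n\ge0$ and each $\Pi^{(k)}\ne1$, such that:
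\begin{description}
\item{(H1)} For each $k$ we have $I(\Lambda^{(k)})=I(\Pi^{(k)})$, $A_\Omega(\Lambda^{(k)})\le A_{\Omega'}(\Pi^{(k)})$, and
\[
x(\Lambda^{(k)})+y(\Lambda^{(k)})-h(\Lambda^{(k)})/2\ge\per(\Pi^{(k)})-1.
\]
\item{(H2)} If $(\Lambda^{(k)},\Pi^{(k)})\ne(\Lambda^{(l)},\Pi^{(l)})$, then no $e_{p,q}$ divides both $\Lambda^{(k)}$ and $\Lambda^{(l)}$.
\item{(H3)} $Q(\Lambda^{(k)},\Lambda^{(l)})=Q(\Pi^{(k)},\Pi^{(l)})$ for $k\ne l$.
\end{description}
\end{definition}

The {\em Hutchings criterion\/} \cite{beyond,choi} says that if $X_\Omega\into X_{\Omega'}$, then each elliptic generator has a solution, which can be chosen with no repeated $h_{p,q}$. It asserts no relation between the solutions for different generators. We will relate them along the following sequences.

\begin{definition}
A {\em chain\/} is a sequence of elliptic generators $1=\Pi_0,\Pi_1,\ldots,\Pi_N$ in which each step is designated as one of two types:
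\begin{itemize}
\item A {\em point step\/} has $\Pi_{i-1}\subset\Pi_i$ and $L(\Pi_i)=L(\Pi_{i-1})+1$. We set $\Delta_i=1$.
\item A {\em product step\/} has $\Pi_i=\Pi_{i-1}\Delta_i$, where $\Delta_i$ is $e_{r,1}$ or $e_{1,r}$ for some $r\ge0$.
\end{itemize}
For $1\le i\le N$, put $\ell_i=L(\Pi_{i-1})+L(\Delta_i)-1$ and
\[
G_i=\{\Lambda\mid L(\Lambda)\ge\ell_i,\;A_\Omega(\Lambda)\le A_{\Omega'}(\Pi_i)\}.
\]
Let $\sim_i$ be the equivalence relation on $G_i$ generated by the inclusions between elements of $G_i$.
\end{definition}

By \eqref{eqn:pick}, $G_i$ contains every solution for $\Pi_i$. It also contains every product of a solution for $\Pi_{i-1}$ with a solution for $\Delta_i$.

\begin{theorem}
\label{thm:main}
Suppose that $X_\Omega\into X_{\Omega'}$, and let $\Pi_0,\ldots,\Pi_N$ be a chain. Then there are solutions $\Gamma_i$ for $\Delta_i$, and nonempty sets $S_i$ of solutions for $\Pi_i$, with the following properties.
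\begin{description}
\item{(a)} If $\Lambda\in S_i$ and $\Theta\in S_j$, then $Q(\Lambda,\Theta)\le Q(\Pi_i,\Pi_j)$.
\item{(b)} Let $\iota_i:S_{i-1}\sqcup S_i\to G_i$ be multiplication by $\Gamma_i$ on $S_{i-1}$ and the inclusion on $S_i$. Form a graph with vertex set $S_0\sqcup\cdots\sqcup S_N$ by joining two elements of $S_{i-1}\sqcup S_i$ whenever their images under $\iota_i$ are $\sim_i$ equivalent. This graph is connected.
\end{description}
\end{theorem}

Apart from allowing a repeated $h_{p,q}$, the nonemptiness of $S_i$ is the Hutchings criterion. Condition (a) expresses intersection positivity, in the spirit of \cite{coyne}. The main new ingredient is (b). In \S\ref{sec:comparison} we give an example which Theorem~\ref{thm:main} obstructs, although it satisfies the Hutchings criterion for every elliptic generator.

To prove the theorem, we close up the target to a toric surface, in which $\Pi_i$ becomes a homology class. Holomorphic curves in this class through the largest possible number of points of $X_\Omega$ give solutions after neck stretching. This use of closed curves follows \cite{hl,alt}. We then move some of the points onto a fixed curve $B_i$, until every curve through them is forced to contain $B_i$. What remains is a curve in the class $\Pi_{i-1}$. Following a connected family of curves through this motion proves (b).

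The paper is arranged as follows. In \S\ref{sec:calc} we derive the obstructions in the applications from Theorem~\ref{thm:main}, and in \S\ref{sec:construct} we construct the embeddings. In \S\ref{sec:closed} and \S\ref{sec:neck} we study closed curves and their limits. The main theorem is proved in \S\ref{sec:proof}.

\section{Calculations using the main theorem}
\label{sec:calc}

\subsection{An inequality for polydisks}

In this section the domain is $P(a,1)$, so that $A_\Omega(\Lambda)=x(\Lambda)+ay(\Lambda)$. Call $\Lambda$ {\em flat\/} if $y(\Lambda)=0$, that is, if it is a power of $e_{1,0}$.

\begin{lemma}
\label{lem:pass}
Apply Theorem~\ref{thm:main} with domain $P(a,1)$. Suppose that each $\Gamma_i$ is flat and that $A_{\Omega'}(\Pi_N)<L(\Pi_N)-1$. Then for some $i$, the set $S_{i-1}\sqcup S_i$ contains a nonflat generator, and
\begin{equation}
\label{eqn:pass}
a\le A_{\Omega'}(\Pi_i)-\ell_i+1.
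\end{equation}
\end{lemma}

\begin{proof}
We have $S_0=\{1\}$, and $1$ is flat. No element of $S_N$ is flat, since it would have action $L(\Pi_N)-1$. So by connectivity, there is an $i$ for which a flat and a nonflat element of $S_{i-1}\sqcup S_i$ have equivalent images in $G_i$. As $\Gamma_i$ is flat, one image is flat and the other is not. Hence $G_i$ contains a flat $\Lambda$ and a nonflat $\Theta$ which are related by an inclusion, necessarily $\Lambda\subset\Theta$. Then
\[
A_{\Omega'}(\Pi_i)\ge x(\Theta)+ay(\Theta)\ge x(\Lambda)+a\ge\ell_i-1+a.\qedhere
\]
\end{proof}

\subsection{Polydisks into polydisks and ellipsoids}

\begin{proof}[Proof of Theorem~\ref{thm:polydisk}(a).]
Assume that $a>b$. Write $(p,r)$ for $e_{1,0}^pe_{0,1}^r$. This generator has $L=(p+1)(r+1)$, and its action for $P(b,c)$ is $pc+rb$. Use the chain of product steps
\[
(0,0),(1,0),(1,1),(2,1),(2,2),\ldots,(k,k),(k+1,k),(k+2,k),\ldots.
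\]
Each $\Gamma_i$ has action at most $b<a$, so it is flat. Since $c<k+1$, the other hypothesis of Lemma~\ref{lem:pass} holds if the chain is long enough.

Here $\ell_i-1=L(\Pi_{i-1})$. With $F(r)=r(b+c-r-1)$, the right side of \eqref{eqn:pass} equals
\[
\begin{array}{ll}
F(r)-(b-r)&\text{if }\Pi_i=(r,r-1),\;1\le r\le k,\\
F(r)&\text{if }\Pi_i=(r,r),\;1\le r\le k,\\
F(k)-(p-k)(k+1-c)&\text{if }\Pi_i=(p,k),\;p>k.
\end{array}
\]
For $r\le k$ we have $b\ge r$ and $F(r)-F(r-1)=b+c-2r\ge0$. So in every case $a\le F(k)$.
\end{proof}

\begin{proof}[Proof of the obstruction in Theorem~\ref{thm:ellipsoid}.]
Order the points of $\Z^2_{\ge0}$ by the value of $q\mu_1+p\mu_2$, breaking ties by $\mu_2$. Let $|\Pi_i|$ be the convex hull of the first $i+1$ points. This defines a chain of point steps with $\ell_i=i$. Since $A_{\Omega'}(\Pi_N)=O(\sqrt N)$, Lemma~\ref{lem:pass} applies for large $N$. By Sylvester's theorem, exactly $g$ nonnegative integers are not values of $q\mu_1+p\mu_2$ on $\Z^2_{\ge0}$. Thus $A_{\Omega'}(\Pi_i)\le i+g$, and \eqref{eqn:pass} gives $a\le g+1$.
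\end{proof}

\subsection{Polydisks into balls}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:ball}.]
Let $\beta_k=(a+1)/k+(k+1)/2$. Suppose that $P(a,1)\into B(c)$, where $c<\beta_k$ for all $k\ge2$ other than $3$. In particular,
\begin{equation}
\label{eqn:contrary}
c<2+\frac a2\le a+1,\qquad c<\frac{a+11}{4}\le\frac{a+8}{3}.
\end{equation}
Apply Theorem~\ref{thm:main} to the chain of product steps $\Pi_i=e_{1,1}^i$, with $N$ large. We reach a contradiction in four steps.

{\em Step 1.\/} A nonflat solution for $e_{1,1}$ has action at least $a+1$, so each $\Gamma_i$ is flat. As $\ell_i=i(i+1)/2+2$, Lemma~\ref{lem:pass} gives an $i$ with $c\ge\beta_i$. Since $\beta_1=a+2$, we must have $i=3$. Hence $S_2\sqcup S_3$ contains a nonflat generator. Also $\beta_3<\beta_4$, which means that $a<5$.

{\em Step 2.\/} We show that $e_{1,0}e_{6,1}\in S_3$.

The generator from Step 1 has a nonflat factor $\Theta$, paired with $e_{1,1}^d$ for some $d\le3$. By (H1),
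\[
dc\ge x(\Theta)+ay(\Theta)\ge3d-1+h(\Theta)/2+(a-1)y(\Theta).
\]
By \eqref{eqn:contrary} this rules out $d=1,2$. So $d=3$ and $\Theta\in S_3$. Since $3c<a+8$ and $a\ge2$, we get $y(\Theta)=1$, $x(\Theta)=7$, and $h(\Theta)=0$. Now $I(\Theta)=18$ forces $\Theta=e_{1,0}e_{6,1}$.

{\em Step 3.\/} Choose $\Lambda\in S_N$, and write $x=x(\Lambda)$ and $y=y(\Lambda)$. We show that $x+y\ge3N-o(N)$, by examining repeated factors as in \cite{cn}.

Call a pair of factors $(\Lambda^{(k)},e_{1,1}^d)$ {\em tight\/} if $x(\Lambda^{(k)})+y(\Lambda^{(k)})<3d$. By (H1), this sum is then $3d-1$, and $h(\Lambda^{(k)})=0$. Suppose that a tight pair occurs twice. Then $Q(\Lambda^{(k)},\Lambda^{(k)})=d^2$ by (H3), so $m(\Lambda^{(k)})=1$ by \eqref{eqn:pick}. Thus $\Lambda^{(k)}=e_{u,v}$ with $uv=d^2$ and $u+v=3d-1$. With $s=u/d$, the action inequality reads $c\ge s+a/s$.

If $d=1$ this gives $c\ge a+1$. If $4\le a<5$ it gives $c\ge2\sqrt a\ge4>(a+11)/4$. If $d\ge2$ and $a\le4$, then $s+1/s\ge5/2$, so $s\ge2$ or $s\le1/2$, and in both cases $c\ge2+a/2$. All of these contradict \eqref{eqn:contrary}.

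So the tight pairs are distinct. There are finitely many possible tight pairs of each degree $d$, and the degrees of all the pairs sum to $N$. Hence only $o(N)$ pairs are tight, which proves the claim.

{\em Step 4.\/} By Step 2 and Theorem~\ref{thm:main}(a),
\[
y+\max_{\mu\in|\Lambda|}(\mu_1+6\mu_2)\le3N.
\]
Thus $x+y\le3N$, and $|\Lambda|$ lies in the trapezoid $0\le\mu_2\le y$, $0\le\mu_1\le3N-y-6\mu_2$. Using \eqref{eqn:pick} and $\per(\Lambda)\le2(x+y)$, we obtain
\[
N^2-3N\le Q(\Lambda,\Lambda)\le6Ny-8y^2.
\]
That is, $(N-4y)(N-2y)\le3N$, so $y\ge N/4-O(1)$. By Step 3,
\[
Nc\ge(x+y)+(a-1)y\ge\frac{a+11}{4}N-o(N).
\]
For large $N$ this contradicts \eqref{eqn:contrary}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ball}, given Theorem~\ref{thm:ball}.]
For $k>2$ we have $\beta_k\ge\beta_2$ if and only if $a\le k-1$. This gives the first bullet. For $a>4$, the term $k=3$ of our upper bound is less than the term $j=1$ of \eqref{eqn:folding}. For $j\ge2$, our term $k=2j$ is less than the term $j$. This gives the second bullet. The $k^{th}$ term of the upper bound is $\beta_k+1-2/k$, which gives the third. The fourth is the inequality of arithmetic and geometric means.
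\end{proof}

\subsection{Comparison with the Hutchings criterion}
\label{sec:comparison}

Theorem~\ref{thm:ball} gives $c_B(32)\ge69/8$. However, the Hutchings criterion does not obstruct the volume filling embedding of $P(32,1)$ into $B(8)$.

To see this, let $\Pi$ be an elliptic generator with action $8d$. Then $L(\Pi)\le\binom{d+2}{2}$ and $\per(\Pi)\le4d$. If $|\Pi|$ has no interior, then $e_{1,0}^d$ is a solution with $d$ factors. Otherwise $\per(\Pi)\le L(\Pi)$. Write $d=8j+s$ with $0\le s\le7$. The rectangle with $x=32j+8s$ and $y=j$ has action $8d$ and at least $\binom{d+2}{2}$ lattice points. Delete its lattice points row by row from the top right, until $L(\Pi)$ remain. The resulting elliptic generator has $x\ge\min(4d,L(\Pi)-1)\ge\per(\Pi)-1$. So it is a solution with one factor.

\section{Constructing embeddings}
\label{sec:construct}

We use inflation \cite{lm}; see also \cite{opshtein} for constructions of embeddings from singular curves. The point here is that inflation along a nodal sphere creates a polydisk whose length gains one for each node.

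\begin{proposition}
\label{prop:inflate}
Let $(M,\omega_0)$ be a closed symplectic four-orbifold with isolated singularities, and let $D\subset M$ be a union of symplectic surfaces. Let $C$ be an immersed symplectic sphere in the smooth locus, whose only singularities are $\delta$ positive transverse double points. Assume that $C\cdot C\ge2\delta$, and that $C$ meets $D$ positively and transversely at smooth points of both. Let $0<a<\omega_0(C)+\delta$.

Then there is a path of symplectic forms $\omega_s$, $s\in[0,1]$, in the classes $[\omega_0]+s\operatorname{PD}[C]$, equal to $\omega_0$ outside a small neighborhood of $C$ and symplectic on $D$, such that $P(a,1)$ symplectically embeds into $(M\setminus D,\omega_1)$.
\end{proposition}

\begin{proof}
Perturb $C$ so that near each node, and each point of $C\cap D$, the two branches are the axes of a Darboux chart \cite[Lem.\ 2.3]{gompf}. Let $u:S^2\to M$ parametrize $C$, and let $\sigma=u^*\omega_0$. Call the preimages of the nodes and of $D$ special points.

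The normal bundle of $u$ has degree $C\cdot C-2\delta\ge0$. Give it a unitary connection with curvature form $\tau\ge0$ supported in a small disk away from the special points. Let $\alpha$ be the connection form, normalized to have period one, so that $d\alpha=-\tau$. Let $\rho=\pi|w|^2$ on the fibers. By the symplectic neighborhood theorem, for small $\epsilon$ the map $u$ extends to an immersion of $\{\rho<\epsilon\}$ which pulls $\omega_0$ back to $\sigma+d(\rho\alpha)$, and which is given by the above charts near the special points. The preimage of $D$ is then a union of fibers. Each node determines two disks of area $\epsilon$ in $S^2$. The immersion is injective, except that it identifies the bidisks over these two disks by $(z,w)\sim(w,z)$.

Choose a nondecreasing function $f(\rho)$ which is $-1$ near $0$ and $0$ near $\epsilon$. Then
\[
\eta=d(f\alpha)=f'\,d\rho\wedge\alpha-f\tau
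\]
extends smoothly over the zero section, and is a Thom form. Define $\omega_s$ by adding $s$ times the pushforward of $\eta$ to $\omega_0$. The pullback of $\omega_s$ to $\{\rho<\epsilon\}$ is
\[
\bigl(\sigma+s\beta-(\rho+sf)\tau\bigr)+(1+sf')\,d\rho\wedge\alpha.
\]
Here $\beta\ge0$ is the contribution of the other branch at each node. It is a two-form on $S^2$, supported in the $2\delta$ disks above, with integral one on each. Since $\sigma-\rho\tau>0$ and $f\le0$, the form $\omega_s$ is symplectic. It is also positive on the fibers, and hence on $D$.

Now choose an embedded disk $U\subset S^2$ which misses $u^{-1}(D)$ and the support of $\tau$, and which contains one of the two disks at each node and misses the other. If $\epsilon$ and the support of $\tau$ are small, we can arrange that $\int_U(\sigma+\beta)>a$. Over $U$ the immersion is injective and avoids $D$, and the connection is trivial. So $\omega_1$ is a product form there, with base area greater than $a$ and fiber area $1+\epsilon$.
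\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polydisk}(b).]
After slightly increasing $b$ and $c$, we may assume that $b>1$, $c>k$, and $a<k(b-2)+c$. Let $M=S^2\times S^2$, with factors of $\omega_0$-areas $b-1$ and $c-k$. Let $C=\{z=w^k\}$, and let $D$ be a generic horizontal sphere together with a generic vertical sphere. Then $\omega_0(C)=k(b-2)+c$, so Proposition~\ref{prop:inflate} embeds $P(a,1)$ into $(M\setminus D,\omega_1)$. The spheres in $D$ are $\omega_1$-orthogonal and have areas $b$ and $c$. By the theorem of Gromov and McDuff \cite[Thm.\ 9.4.7]{msbook}, there is a symplectomorphism from $(M,\omega_1)$ to a product taking them to the two factors. Thus $(M\setminus D,\omega_1)$ is the interior of $P(b,c)$.
\end{proof}

For the remaining embeddings, let $M$ be the weighted projective plane ${\mathbb P}(1,p,q)$, and let $D$ be its divisor at infinity. Choose the standard K\"ahler form $\omega_0$ for which $M\setminus D$ is the interior of $E(tp,tq)$. Since $H^2(M;\R)=\R$, we have $[\omega_s]=\lambda_s[\omega_0]$ with $\lambda_s\ge1$. Apply Moser's argument to the forms $\omega_s/\lambda_s$. The primitives can be adjusted by exact forms to vanish on the symplectic normal bundle of $D$, and then the isotopy preserves $D$. Hence $(M\setminus D,\omega_1)$ is the interior of $E(\lambda_1tp,\lambda_1tq)$.

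\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:ball}.]
Let $k$ attain the minimum, and let $c$ exceed the minimum. Then $a-1\ge k(k-1)/2$, by comparison with the term $k-1$ when $k>1$. Hence $c>k$. Take $p=q=1$ and $t=c-k$, and let $C$ be a generic rational plane curve of degree $k$. It has $\delta=\binom{k-1}{2}$ nodes. Our choice of $c$ says exactly that $a<k(c-k)+\delta$. Since $\lambda_1t=c$, Proposition~\ref{prop:inflate} embeds $P(a,1)$ into $B(c)$.
\end{proof}

\begin{proof}[Proof of the embedding in Theorem~\ref{thm:ellipsoid}.]
Give the affine coordinates $z,w$ the weights $q,p$. Let $C$ be the closure of the Chebyshev curve $T_p(z)=T_q(w)$. It is parametrized by the immersion $(T_q,T_p)$ and has $g$ nodes. It meets $D$ transversely at one smooth point of $M$, and $C\cdot C=pq$. Thus $[\omega_0]=t\operatorname{PD}[C]$ and $\lambda_1t=1+t$. Proposition~\ref{prop:inflate} embeds $P(g,1)$ into $E((1+t)p,(1+t)q)$ for every $t>0$.
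\end{proof}

\section{Closed curves in a toric surface}
\label{sec:closed}

For the rest of the paper, assume that $X_\Omega\into X_{\Omega'}$, and fix a chain $\Pi_0,\ldots,\Pi_N$. A {\em $J$-current\/} is a finite sum of irreducible somewhere injective $J$-holomorphic curves with positive integer multiplicities.

\subsection{Closing up the target}

Write $\sigma_\Pi(v)=\max_{\mu\in|\Pi|}\langle v,\mu\rangle$. For each point step, let $u_i$ be the new lattice point, and choose a primitive $v_i\in\Z^2_{\ge0}$ with $\langle v_i,u_i\rangle>\sigma_{\Pi_{i-1}}(v_i)$.

Choose a convex toric domain $X_{\Omega''}$, containing $X_{\Omega'}$ in its interior, such that $\Omega''$ is a Delzant polygon. Let $V$ be the set of primitive outer normals of its edges off the axes. We require $V$ to contain $(1,0)$, $(0,1)$, the vectors $v_i$, and the normal $(q,p)$ of each symbol $e_{p,q}$ of each generator contained in $\Pi_N$. Such polygons exist arbitrarily close to $\Omega'$: take a rational approximation, and add a small polygon whose normal fan is a suitable smooth refinement.

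Let $(M,\omega)$ be the corresponding toric surface. Let $D=\bigcup_{v\in V}D_v$ be the union of the spheres over these edges. Then $M\setminus D$ is the interior of $X_{\Omega''}$, so we may regard $X_\Omega$ as a subset of $M\setminus D$.

We need some standard facts about toric surfaces. The classes $[D_v]$ form a basis of $H_2(M)$. If $\Pi$ is elliptic and all of its normals lie in $V$, define
\[
[\Pi]=\sum_{v\in V}\sigma_\Pi(v)[D_v].
\]
Then $[\Pi]\cdot[D_{(q,p)}]$ is the exponent of $e_{p,q}$ in $\Pi$. So the classes $[\Pi]$ are exactly those which meet every $D_v$ nonnegatively, and products of generators correspond to sums of classes. These classes are nef, and
\[
[\Pi]\cdot[\Pi']=Q(\Pi,\Pi'),\qquad c_1([\Pi])=\per(\Pi),\qquad\omega([\Pi])=A_{\Omega''}(\Pi).
\]
In particular, $[\Pi]^2+c_1([\Pi])=I(\Pi)$.

\begin{lemma}
\label{lem:divisor}
Let $J$ be an almost complex structure for which $D$ is holomorphic. Let $\cur=\cur'+\sum_vm_vD_v$ be a $J$-current in the class $[\Pi]$, where $\cur'$ has no component in $D$.
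\begin{description}
\item{(a)} $[\cur']=[\Pi']$ for some $\Pi'\subset\Pi$, and $\Pi'=\Pi$ only if all $m_v$ vanish.
\item{(b)} Suppose that $\Pi=\Pi_i$ is reached by a point step, and that $\cur$ passes through a point of $D_{v_i}$ lying on no other $D_v$. Then $m_v\ge\sigma_{\Pi_i}(v)-\sigma_{\Pi_{i-1}}(v)$ for all $v$.
\end{description}
\end{lemma}

\begin{proof}
By intersection positivity $[\cur']=[\Pi']$ for some $\Pi'$, and then $\sigma_{\Pi'}(v)=\sigma_\Pi(v)-m_v$. This proves (a).

For (b), suppose that $u_i\in|\Pi'|$. Then $m_{v_i}=0$. Also $u_i$ is the only point of $|\Pi'|$ maximizing $\langle v_i,\cdot\rangle$, so $[\Pi']\cdot[D_{v_i}]=0$ and $\cur'$ misses $D_{v_i}$. This contradicts the hypothesis. Hence $u_i\notin|\Pi'|$, and so $\Pi'\subset\Pi_{i-1}$.
\end{proof}

\subsection{Moving point constraints}

We give the space of currents its weak topology. A {\em continuum\/} is a compact connected set. We will use repeatedly that a sequence of continua in a compact metrizable space has a subsequence converging to a continuum in the Hausdorff sense.

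\begin{lemma}
\label{lem:continuum}
Suppose that $Q(\Pi,\Pi)>0$, or that $\Pi$ is $e_{1,0}$ or $e_{0,1}$. Let $n=L(\Pi)-1$, let $J$ be $\omega$-tame, and let $z_1,\ldots,z_n:[0,N]\to M$ be continuous. Then there is a continuum of pairs $(t,\cur)$, projecting onto $[0,N]$, in which each $\cur$ is a $J$-current in the class $[\Pi]$ through $z_1(t),\ldots,z_n(t)$.
\end{lemma}

\begin{proof}
The class $A=[\Pi]$ pairs nonnegatively with every exceptional class. It either has positive square or is the fiber class of a ruling. For such a class on a rational surface, the theory of Taubes's Gromov invariant \cite{taubes,mcduff} gives the following. Along a generic path of tame almost complex structures and $n$-tuples of points, every holomorphic current in the class $A$ through the points is a connected embedded curve. These curves form a compact one-manifold with boundary over the ends of the path. The number of curves over either end is congruent to $\operatorname{Gr}(A)$ modulo $2$. Since $\omega(K_M-A)<0$, Taubes's equivalence with the Seiberg-Witten invariant \cite{taubes} and the wall crossing formula \cite{liliu} give $\operatorname{Gr}(A)=\pm1$.

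So some arc of this one-manifold joins the two ends. Let the generic path converge to $(J,z_1(t),\ldots,z_n(t))$. By Gromov compactness, a Hausdorff limit of these arcs has the required properties.
\end{proof}

\section{Stretching the neck}
\label{sec:neck}

\subsection{Review of the index inequalities}

We use the following from \cite[Lem.\ 5.4]{beyond} and its proof. Given $T>0$, there is a star-shaped domain $X\subset X_\Omega$, arbitrarily close to $X_\Omega$, whose boundary $Y$ has a nondegenerate contact form with these properties below action $T$:
\begin{itemize}
\item Orbit sets correspond to generators. The orbits $h_{p,q}$ are positive hyperbolic. The orbits $e_{p,q}$ are elliptic with small positive rotation angle, namely $T$-positive in the sense of \cite[Def.\ 4.1]{beyond}.
\item The orbit set $\Lambda$ has ECH index $I(\Lambda)$, and its action ${\mathcal A}(\Lambda)$ is arbitrarily close to $A_\Omega(\Lambda)$.
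\item In a suitable trivialization, the relative Chern number of $\Lambda$ is $x(\Lambda)+y(\Lambda)$. The Conley-Zehnder index is $1$ on covers of $e_{p,q}$ and $0$ on covers of $h_{p,q}$.
\end{itemize}
Only finitely many generators have action below a given bound. So we can choose $\Omega''$ and $X$ such that for all elliptic $\Pi\subset\Pi_N$,
\begin{equation}
\label{eqn:action}
{\mathcal A}(\Lambda)\le\omega([\Pi])\quad\Longrightarrow\quad A_\Omega(\Lambda)\le A_{\Omega'}(\Pi).
\end{equation}
Call $\Lambda$ {\em short\/} if $A_\Omega(\Lambda)\le A_{\Omega'}(\Pi_N)$. We take $T$ larger than the actions of all products of two short generators, and of the finitely many generators used in the proof of Lemma~\ref{lem:nest}.

Let $W=M\setminus\operatorname{int}X$, and let $\overline X$ and $\overline W$ be the completions by cylindrical ends. Fix a compatible almost complex structure $J$ which is the toric one near $D$, is cylindrical and compatible with the contact form near $Y$, and is otherwise generic. It induces almost complex structures on $\overline X$, $\R\times Y$, and $\overline W$. Every somewhere injective irreducible curve with at least one end has Fredholm index $\ind\ge0$. Fix generic points $\xi_1,\xi_2,\ldots$ in the interior of $X$. A curve in $\overline X$ without multiple components which passes through $j$ of them then has $\ind\ge2j$.

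We need three general facts about the ECH index $I$.
\begin{description}
\item{(E1)} A curve without multiple components has $\ind\le I$. If equality holds, then its ends at positive hyperbolic orbits are simple \cite[\S3.4, \S3.9]{notes}.
\item{(E2)} A $J$-current in $\R\times Y$ has $I\ge0$, with equality only if it consists of trivial cylinders \cite[Prop.\ 3.7]{notes}.
\item{(E3)} Somewhere injective irreducible curves $C,C'$ in $\overline W$ whose orbit sets are short satisfy
\[
I(C+C')\ge I(C)+I(C')+2C\star C'.
\]
If $C\ne C'$, then $C\star C'\ge0$ is their intersection number, and equality above implies that they do not both have ends at covers of the same elliptic orbit. Also
\[
2C\star C\ge2g(C)-2+\ind(C)+h(C)+2e(C),
\]
where $g(C)$ is the genus, $h(C)$ is the number of hyperbolic ends, and $e(C)$ is the total multiplicity of the elliptic ends \cite[Prop.\ 4.8]{beyond}.
\end{description}

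\subsection{Curves in the neck and in the complement}

The next lemma has an analogue for $T^3$ in \cite{hs}.

\begin{lemma}
\label{lem:nest}
If a $J$-current in $\R\times Y$ has positive orbit set $\Lambda$ and negative orbit set $\Theta$, both short, then $\Theta\subset\Lambda$.
\end{lemma}

\begin{proof}
Otherwise $Q(\Theta,e)\ge Q(\Lambda,e)+1$ for some $e=e_{p,q}$ which is parallel to an axis or to an edge of $\Lambda$. Add $r=I(\Lambda)+1$ copies of the trivial cylinder over $e$ to the current. By \eqref{eqn:pick}, the result has ECH index
\[
I(\Lambda e^r)-I(\Theta e^r)\le I(\Lambda)-2r<0.
\]
This contradicts (E2).
\end{proof}

Let $C\subset\overline W$ be a somewhere injective irreducible curve not contained in $D$, with negative orbit set $\Lambda$. Capping it off in the ball $X$ gives a class in $H_2(M)$. This class has positive area and meets each $D_v$ nonnegatively, so it equals $[\Pi]$ for some $\Pi\ne1$. Call $(\Lambda,\Pi)$ the {\em type\/} of $C$. We only consider curves with $\Pi\subset\Pi_N$. The following lemma adapts the computations in \cite[\S6]{beyond}.

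\begin{lemma}
\label{lem:outer}
Let $C$ and $C'$ have types $(\Lambda,\Pi)$ and $(\Lambda',\Pi')$.
\begin{description}
\item{(a)} $I(\Lambda)\le I(\Pi)$. If equality holds, then the pair $(\Lambda,\Pi)$ satisfies (H1).
\item{(b)} $Q(\Lambda,\Lambda')\le Q(\Pi,\Pi')$. If equality holds and $C\ne C'$, then no $e_{p,q}$ divides both $\Lambda$ and $\Lambda'$.
\end{description}
\end{lemma}

\begin{proof}
If $C$ is closed, then $\Lambda=1$ and $I(\Pi)>0$, and both statements are clear. So assume that both curves have ends. Positivity of area gives ${\mathcal A}(\Lambda)\le\omega([\Pi])$. Hence $A_\Omega(\Lambda)\le A_{\Omega'}(\Pi)$ by \eqref{eqn:action}, and in particular $\Lambda$ is short. The same holds for $C'$.

(a) By (E1) and additivity of the ECH index,
\[
0\le\ind(C)\le I(C)=I(\Pi)-I(\Lambda).
\]
The Chern numbers and Conley-Zehnder indices above give
\begin{equation}
\label{eqn:fredholm}
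\ind(C)=2g(C)-2+h(C)+2\bigl(\per(\Pi)-x(\Lambda)-y(\Lambda)\bigr).
\end{equation}
If $I(\Lambda)=I(\Pi)$, then $\ind(C)=0$, and $h(C)=h(\Lambda)$ by (E1). The last inequality in (H1) now follows from $g(C)\ge0$.

(b) By \eqref{eqn:pick},
\[
I(C+C')-I(C)-I(C')=2Q(\Pi,\Pi')-2Q(\Lambda,\Lambda').
\]
So (b) follows from (E3) once we know that $C\star C\ge0$. This is clear if $C$ has an elliptic end. Otherwise $\ind(C)+h(C)$ is positive, and it is even by \eqref{eqn:fredholm}, so again $C\star C\ge0$.
\end{proof}

\subsection{Limits of closed curves}

Inserting a neck $[0,R]\times Y$ between $X$ and $W$ gives an $\omega$-tame almost complex structure $J_R$ on $M$. Consider a sequence of $J_R$-currents in a class $[\Pi]$, with $\Pi\subset\Pi_N$ and $R\to\infty$. By Lemma~\ref{lem:divisor}(a) and adjunction, there are finitely many possibilities for the classes, multiplicities, and genera of their components. By \cite{sft}, a subsequence converges to a broken current. This has a bottom level in $\overline X$, possibly some levels in $\R\times Y$, and a top level in $\overline W$. All of its orbit sets have action at most $\omega([\Pi])$. The {\em inner generator\/} of the limit is the positive orbit set of the bottom level.

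\begin{lemma}
\label{lem:limit}
Suppose that the currents in the sequence all pass through a fixed set of $j$ of the points $\xi_k$. Let $\Lambda$ be the inner generator of the limit.
\begin{description}
\item{(a)} $L(\Lambda)\ge j+1$ and $A_\Omega(\Lambda)\le A_{\Omega'}(\Pi)$.
\item{(b)} If $j=L(\Pi)-1$, then the top level has no component in $D$. Moreover $\Lambda$ is a solution for $\Pi$, whose pairs of factors are the types of the components of the top level, repeated according to multiplicity.
\end{description}
\end{lemma}

\begin{proof}
Reduce all multiplicities in the bottom level to one, and let $\Lambda_0$ be the resulting orbit set. Then $2j\le I(\Lambda_0)\le I(\Lambda)$ by (E1) and \eqref{eqn:pick}. Together with \eqref{eqn:action}, this proves (a).

Let $(\Lambda^{(k)},\Pi^{(k)})$ be the types of the components of the top level not in $D$, with repetition. As in Lemma~\ref{lem:divisor}(a), we have $\prod_k\Pi^{(k)}\subset\Pi$, with equality only if no component lies in $D$. By (E2), Lemma~\ref{lem:outer}, and \eqref{eqn:pick},
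\[
2j\le I(\Lambda)\le I\Bigl(\prod_k\Lambda^{(k)}\Bigr)\le I\Bigl(\prod_k\Pi^{(k)}\Bigr)\le I(\Pi).
\]
In case (b), equality holds throughout. The last equality gives $\prod_k\Pi^{(k)}=\Pi$. The second shows that the levels in $\R\times Y$ consist of trivial cylinders, so $\Lambda=\prod_k\Lambda^{(k)}$. The third gives equality in Lemma~\ref{lem:outer}(a) for each $k$, and in Lemma~\ref{lem:outer}(b) for each pair $k\ne l$. These imply (H1), (H2), and (H3).
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
We may assume that $Q(\Pi_N,\Pi_N)>0$. Otherwise, append the product step $\Pi_{N+1}=\Pi_Ne_{1,1}$ and apply the theorem. Then discard the vertices and edges arising from the added step, and keep only the component containing $S_0=\{1\}$. This component meets each $S_i$, because a path from $S_0$ to $S_{N+1}$ visits $S_N$ before using a discarded edge.

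Write $n_i=L(\Pi_i)-1$. The proof has four steps.

{\em Step 1.\/} Fix a large $R$. For each $i\ge1$, we construct a $J_R$-current $B_i$ in the class $[\Pi_i]-[\Pi_{i-1}]$, and points $\zeta_k$ for $n_{i-1}<k\le n_i$, such that:
\begin{itemize}
\item Every $J_R$-current in the class $[\Pi_i]$ through these points is the sum of $B_i$ and a $J_R$-current.
\item $\zeta_k=\xi_k$ for $n_{i-1}<k<\ell_i$.
\end{itemize}

For a point step, let $B_i=\sum_v(\sigma_{\Pi_i}(v)-\sigma_{\Pi_{i-1}}(v))D_v$, and choose $\zeta_{n_i}\in D_{v_i}$ as in Lemma~\ref{lem:divisor}(b). The second bullet is vacuous.

For a product step, Lemma~\ref{lem:continuum} provides a $J_R$-current $B_i$ in the class $[\Delta_i]$ through the $L(\Delta_i)-1$ points $\xi_k$ with $n_{i-1}<k<\ell_i$. If $R$ is large, then $B_i$ has no component in $D$, by Lemma~\ref{lem:limit}(b). Its components therefore give a factorization of the single symbol $\Delta_i$. So $B_i$ is one irreducible curve with multiplicity one. Since $L(\Delta_i)=Q(\Delta_i,\Delta_i)+2$, equation \eqref{eqn:pick} gives
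\[
n_i-n_{i-1}=[\Pi_i]\cdot[B_i]+1.
\]
Choose the $\zeta_k$ to be distinct points of $B_i$ satisfying the second bullet. The first bullet then follows from intersection positivity.

{\em Step 2.\/} We now move the points, with $R$ still fixed. For $n_{i-1}<k\le n_i$, choose a path $z_k:[0,N]\to M$ with
\[
z_k(t)=\zeta_k\text{ for }t\le i-\tfrac23,\qquad z_k(t)=\xi_k\text{ for }t\ge i-\tfrac13.
\]
Take it to be constant if $k<\ell_i$. We claim that there is a continuum $K_R$ of pairs $(t,\cur)$, projecting onto $[0,N]$, such that for each $i=0,\ldots,N$:
\begin{description}
\item{$(*_i)$} If $t<i+\frac13$, then $\cur_i:=\cur-B_N-\cdots-B_{i+1}$ is a $J_R$-current in the class $[\Pi_i]$ through $z_1(t),\ldots,z_{n_i}(t)$.
\end{description}

We prove a stronger statement by downward induction on $i$: if $z_1,\ldots,z_{n_i}$ are replaced by arbitrary continuous paths, then some continuum projecting onto $[0,N]$ satisfies $(*_i),\ldots,(*_N)$. The case $i=N$ is Lemma~\ref{lem:continuum}, and the case $i=0$ is the claim.

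Assume the statement for $i$, and let $z_1,\ldots,z_{n_{i-1}}$ be arbitrary. Since $B_i$ has real codimension two, we can perturb these paths to avoid it. Take a continuum satisfying $(*_i),\ldots,(*_N)$ for the perturbed paths. When $t<i-\frac23$, Step 1 shows that $\cur_{i-1}=\cur_i-B_i$ is a $J_R$-current. It passes through the first $n_{i-1}$ points, because they do not lie on $B_i$. So $(*_{i-1})$ holds as well. Now let the perturbation tend to zero and take a Hausdorff limit. By Gromov compactness, $(*_{i-1}),\ldots,(*_N)$ persist in the limit. This completes the induction.

{\em Step 3.\/} We now let $R\to\infty$. Restrict each current to $X\cup([0,R]\times Y)$, and regard the restriction as a two-dimensional current on $\overline X$. These restrictions have uniformly bounded mass on each compact set, so they lie in a compact metrizable space. Pass to a sequence of values of $R$ along which each $B_i$ converges to a broken current, and the images of the $K_R$ converge to a continuum $K$. This continuum projects onto $[0,N]$.

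Let $\overline B_i$ be the bottom level of the limit of $B_i$, and let $\Gamma_i$ be its orbit set. For a point step, $\overline B_i=0$ and $\Gamma_i=1$. For a product step, $\Gamma_i$ is a solution for $\Delta_i$ by Lemma~\ref{lem:limit}(b).

Let $\kappa=(t,\overline\cur)\in K$ with $t\le i$. By $(*_i)$, the current
\[
\overline\cur_i=\overline\cur-\overline B_N-\cdots-\overline B_{i+1}
\]
is the bottom level of a limit of the currents $\cur_i$. Let $\Lambda_i(\kappa)$ be its orbit set. By construction,
\begin{equation}
\label{eqn:junction}
\Lambda_i(\kappa)=\Lambda_{i-1}(\kappa)\,\Gamma_i\qquad\text{if }t\le i-1.
\end{equation}

If $t=i$, then the approximating currents $\cur_i$ eventually pass through $\xi_1,\ldots,\xi_{n_i}$. So $\Lambda_i(\kappa)$ is a solution for $\Pi_i$ by Lemma~\ref{lem:limit}(b). Let $S_i$ be the nonempty set of solutions obtained in this way. Their pairs of factors are types of curves in $\overline W$, all for the same almost complex structure. Summing Lemma~\ref{lem:outer}(b) over the factors proves part (a) of the theorem.

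{\em Step 4.\/} It remains to prove part (b). Let $K^i$ be the part of $K$ with $i-1\le t\le i$. For $\kappa\in K^i$, the approximating currents $\cur_i$ eventually pass through $\xi_1,\ldots,\xi_{\ell_i-1}$. So $\Lambda_i(\kappa)\in G_i$ by Lemma~\ref{lem:limit}(a).

The $\sim_i$ class of $\Lambda_i(\kappa)$ is locally constant on $K^i$. Indeed, suppose that $\kappa_\nu\to\kappa$ in $K^i$. Since $G_i$ is finite, it suffices to treat the case where $\Lambda_i(\kappa_\nu)$ is a fixed generator $\Lambda$. By compactness for holomorphic currents with a fixed orbit set \cite[\S5.3]{notes}, a subsequence of the corresponding currents in $\overline X$ converges to a broken current. Its bottom level is $\overline\cur_i$, and its highest orbit set is $\Lambda$. Applying Lemma~\ref{lem:nest} to its levels in $\R\times Y$ gives $\Lambda_i(\kappa)\subset\Lambda$. Hence $\Lambda_i(\kappa)\sim_i\Lambda$.

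Now let $Z$ be the vertex set of one component of the graph in part (b). Let $U^i$ be the set of $\kappa\in K^i$ for which $\Lambda_i(\kappa)$ is equivalent to an element of $\iota_i(Z\cap(S_{i-1}\sqcup S_i))$. We have just shown that $U^i$ is open and closed in $K^i$. Consider a point $\kappa$ with $t=i$. If $i>0$, it lies in $U^i$ exactly when the vertex $\Lambda_i(\kappa)\in S_i$ lies in $Z$. If $i<N$, then by \eqref{eqn:junction} the same condition characterizes membership in $U^{i+1}$. So the sets $U^i$ agree on overlaps, and their union is nonempty, open, and closed in $K$. As $K$ is connected, this union is all of $K$. Hence $Z$ contains every vertex.
\end{proof}

\begin{thebibliography}{99}

\bibitem{sft} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki and E. Zehnder, {\em Compactness results in symplectic field theory\/}, Geom. Topol. {\bf 7} (2003).

\bibitem{choi} K. Choi, {\em Combinatorial embedded contact homology for toric contact manifolds\/}, J. Symplectic Geom. {\bf 14} (2016).

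\bibitem{cn} K. Christianson and J. Nelson, {\em Symplectic embeddings of four-dimensional polydisks into balls\/}, Algebr. Geom. Topol. {\bf 18} (2018).

\bibitem{coyne} T. Coyne, {\em Obstructions in symplectic embedding problems for four-dimensional convex toric domains\/}, arXiv:2610.07530.

\bibitem{dnnwy} L. Digiosia, J. Nelson, H. Ning, M. Weiler and Y. Yang, {\em Symplectic embeddings of four-dimensional polydisks into half integer ellipsoids\/}, arXiv:2010.06687.

\bibitem{gompf} R. Gompf, {\em A new construction of symplectic manifolds\/}, Ann. of Math. {\bf 142} (1995).

\bibitem{hk} R. Hind and E. Kerman, {\em New constraints on Lagrangian embeddings and the shape invariant\/}, arXiv:2602.10291.

\bibitem{hl} R. Hind and S. Lisi, {\em Symplectic embeddings of polydisks\/}, Selecta Math. {\bf 21} (2015).

\bibitem{ho} R. Hind and E. Opshtein, {\em Squeezing Lagrangian tori in dimension 4\/}, Comment. Math. Helv. {\bf 95} (2020).

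\bibitem{hz} R. Hind and J. Zhang, {\em The shape invariant and Banach--Mazur geometry\/}, arXiv:2611.40449.

\bibitem{notes} M. Hutchings, {\em Lecture notes on embedded contact homology\/}, in Contact and symplectic topology, Bolyai Soc. Math. Stud. {\bf 26} (2014).

\bibitem{beyond} M. Hutchings, {\em Beyond ECH capacities\/}, Geom. Topol. {\bf 20} (2016). Statement numbers refer to arXiv:1409.1352.

\bibitem{alt} M. Hutchings, {\em An elementary alternative to ECH capacities\/}, Proc. Natl. Acad. Sci. USA {\bf 119} (2022).

\bibitem{hs} M. Hutchings and M. Sullivan, {\em Rounding corners of polygons and the embedded contact homology of $T^3$\/}, Geom. Topol. {\bf 10} (2006).

\bibitem{lm} F. Lalonde and D. McDuff, {\em The classification of ruled symplectic 4-manifolds\/}, Math. Res. Lett. {\bf 3} (1996).

\bibitem{liliu} T.-J. Li and A. Liu, {\em General wall crossing formula\/}, Math. Res. Lett. {\bf 2} (1995).

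\bibitem{mcduff} D. McDuff, {\em Lectures on Gromov invariants for symplectic 4-manifolds\/}, in Gauge theory and symplectic geometry, Kluwer, 1997.

\bibitem{msbook} D. McDuff and D. Salamon, {\em $J$-holomorphic curves and symplectic topology\/}, second edition, Amer. Math. Soc., 2012.

\bibitem{ms} D. McDuff and F. Schlenk, {\em The embedding capacity of 4-dimensional symplectic ellipsoids\/}, Ann. of Math. {\bf 175} (2012).

\bibitem{mst} M. Miranda, P. A. S. Salom\~ao and J. Trejos, {\em Obstructions to symplectic embeddings between toric domains\/}, arXiv:2608.27905.

\bibitem{opshtein} E. Opshtein, {\em Symplectic packings in dimension 4 and singular curves\/}, arXiv:1110.2385.

\bibitem{schlenk} F. Schlenk, {\em Embedding problems in symplectic geometry\/}, de Gruyter, 2005.

\bibitem{taubes} C. H. Taubes, {\em Seiberg-Witten and Gromov invariants for symplectic 4-manifolds\/}, International Press, 2000.

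\end{thebibliography}

\end{document}
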